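# Limits of Azumaya algebras and desingularization of moduli of vector bundles in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scheme of limits of rank 4 Azumaya algebras is smooth over $\mathbb Z$, and this desingularizes the moduli space of rank 2 bundles on a curve. We treat higher rank. We resolve the moduli space of semistable bundles of any rank $r$ and degree $d$, in equal or mixed characteristic, provided the positive residue characteristics exceed $\gcd(r,d)$. In all characteristics we construct a resolution by a smooth stack with finite stabilizers. We also determine exactly which singularities occur on schemes of limits of Azumaya algebras: all the reduced, equidimensional, flat ones.

## 1. Introduction

### 1.1. Previous results

Let $M$ be the moduli space of semistable bundles of rank $r$ and degree $d$ on a curve of genus at least 2, and put $n=\gcd(r,d)$. If $n=1$, then $M$ is smooth.

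In rank 2, desingularizations were constructed by Narasimhan–Ramanan [NR] and Seshadri [Se2]. Nori, in an appendix to [Se2], did the same for invariants of $2\times2$ matrices. The local model for the constructions of Seshadri and Nori is the scheme $\mathsf S_n$ of limits of Azumaya algebras of rank $n^2$. Venkata Balaji [VB1] proved that $\mathsf S_2$ is smooth over any base and commutes with base change, which extends both desingularizations to all characteristics. In [VB2] he identified these limits with even Clifford algebras of line-bundle-valued ternary quadratic forms.

In higher rank the following is known.

* Le Bruyn and Reichstein [LR] proved that $\mathsf S_n$ is singular for $n\ge3$. See [Bal] for a recent account and for other structure groups.
* In characteristic 0, Kirwan [Kir] gave a partial desingularization of $M$, and Hironaka's theorem gives a resolution. By spreading out, a resolution exists in characteristics above an unspecified bound depending on the rank and genus.
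* Edidin and Rydh [ER] extended Kirwan's procedure to stacks with good moduli spaces. This requires linearly reductive stabilizers at closed points. It therefore does not apply to $M$ in any positive characteristic when $n\geq2$.

### 1.2. New results

Let $S$ be a scheme of finite type over a Nagata ring, for example a field, $\mathbb Z$, or a complete discrete valuation ring. Let $M$ be one of the following $S$-schemes, and let $M^s\subset M$ be its stable locus.

(i) The moduli space of semistable bundles of rank $r$ and degree $d$ on a smooth projective family $C/S$ of geometrically connected curves of genus at least 2. Here $n=\gcd(r,d)$.

(ii) The same space with fixed determinant, assuming that $n$ is invertible on $S$.

(iii) The scheme of matrix invariants $\mathrm{Mat}_n^m/\!/\mathrm{GL}_n$, with $m\ge2$.

**Theorem A.**

1. *There is a canonical algebraic stack $\mathcal N$, smooth over $S$ and with finite inertia, and a proper morphism $\mathcal N\to M$ that is an isomorphism over $M^s$. The complement of $M^s$ is a relative simple normal crossings divisor. The universal Azumaya algebra extends to $\mathcal N$ (to $C\times_S\mathcal N$ in cases (i) and (ii)). The construction commutes with base change.*
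2. *Suppose that $n!$ is invertible on $S$. Then the stabilizers of $\mathcal N$ are diagonalizable. Moreover, there is a smooth $S$-scheme $\widetilde M$ and a projective morphism $\widetilde M\to M$ that is an isomorphism over $M^s$, such that the complement of $M^s$ is a relative simple normal crossings divisor.*

For example, in genus at least 2 the moduli spaces of rank 3 bundles have resolutions in every characteristic $p\ge5$.

For $0<p\le n$, I obtain only the stack, and not a resolution by a scheme. The next result shows that wild stabilizers cannot in general be removed from part 1.

**Proposition B.** *Let $M=\mathrm{Mat}_p^m/\!/\mathrm{GL}_p$ over a field of characteristic $p$, with $m\geq2$. There is no tame stack, proper over $M$ and isomorphic to it over $M^s$, to which the universal Azumaya algebra extends.*

Now let $R$ be $\mathbb Z$, $\mathbb Q$ or $\mathbb F_p$. Define $\mathsf S_{n,R}$ as the schematic closure of the Azumaya locus in the scheme of unital associative algebra structures on $R^{n^2}$. It is integral and flat over $R$. Sending a structure to its unit vector is a Zariski locally trivial fibration. Its fibre is the scheme $\mathrm{SpAzu}$ of [VB1, VB2], so the two schemes have the same singularities.

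Following Vakil [Vak], a *singularity type* is a class of pointed schemes for the equivalence relation generated by smooth pointed morphisms.

**Theorem C.** *Let $X$ be of finite type over $R$, and let $\xi\in X$. The singularity type of $(X,\xi)$ occurs on some $\mathsf S_{n,R}$ if and only if $X$ is reduced, equidimensional and flat over $R$ near $\xi$. In that case it occurs for all sufficiently large $n$.*

Thus no property of the singularities survives from rank 4 beyond those forced by the definition.

**Corollary D.**

1. *For large $n$, the scheme $\mathsf S_{n,R}$ is neither normal nor Cohen–Macaulay. Every normal singularity that is flat and of finite type over $R$ occurs on the normalization of some $\mathsf S_{n,R}$.*
2. *For each prime $p$ and all large $n$, the fibre $\mathsf S_{n,\mathbb Z}\otimes\mathbb F_p$ has an irreducible component containing no Azumaya algebra. So the formation of $\mathsf S_n$ does not commute with base change, even as a set.*
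3. *All the singularity types in Theorem C occur on Nori's models of matrix invariants. When $R$ is a field, they also occur on the $\mathrm{GL}_{n^2}^3$-orbit closures of the matrix multiplication tensors.*

These orbit closures were previously known to be non-normal [BI].

The proof of Theorem A follows Kirwan's strategy and uses the local quivers of Le Bruyn–Procesi [LP]. As in [Wło], blow-ups are replaced by deformations to the normal cone. The main point is to find a class of actions that is preserved by this operation in every characteristic, and for which the centres are smooth. The proof of Theorem C realizes deformations to the normal cone inside $\mathsf S_n$. It then uses Mnëv universality and a Newton approximation argument in the style of Tougeron and Elkik.

## 2. Actions of quiver type

Let a split reductive group $\Gamma$ act on an $S$-scheme $U$ of finite type. A *quotient* is an affine invariant morphism $\pi:U\to M$ to a separated $S$-scheme with $\mathcal O_M=(\pi_*\mathcal O_U)^\Gamma$. We use the following standard facts [Se1, Alp].

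* Invariants of finitely generated algebras are finitely generated.
* The map $[U/\Gamma]\to M$ is surjective and universally closed. In particular, $\pi(V(J))=V(J^\Gamma)$ for an invariant ideal $J$.
* Two geometric points have the same image exactly when their orbit closures meet.

### 2.1. Admissible modules

Let $k$ be algebraically closed, let $B=\prod_i\operatorname{End}(V_i)$, and put $H=B^\times$. A *quiver module* is a finite-dimensional $B$-bimodule $Q$, with $H$ acting by conjugation. Thus
$$Q=\bigoplus_{i,j}\operatorname{Hom}(V_i,V_j)^{\oplus a_{ij}}$$
is the representation space of a quiver. The invariants $Q^H$ consist of the scalar matrices on the loops.

For an $H$-module $W$, put $\overline W=W/W^H$. Call $W$ *admissible* if $\overline W\cong\overline Q$ for some quiver module $Q$. A *trivial* module is one on which $H$ acts trivially.

**Lemma 2.1.** *Let $W$ be admissible.*

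1. *We have $H^j(H,W)=0$ for $j>0$, and $\overline W^H=0$.*
2. *If $K\subset W$ is trivial, then $\overline{W/K}=\overline W$. If $W\subset W'$ and $W'/W$ is trivial, then $\overline{W'}=\overline W$. In particular, $W/K$ and $W'$ are admissible.*

*Proof.* The modules $k$ and $V_i$ are both Weyl modules and induced modules. Hence all higher Ext groups between them vanish [Jan, II.4.13]. So $Q$ and $Q^H$ have no higher cohomology, and $\overline Q$ has no cohomology in any degree. This proves 1. Part 2 follows by taking invariants and using $H^1(H,K)=H^1(H,W)=0$. ∎

### 2.2. The definition

Let $G=\mathrm{GL}_N$ act through $\mathrm{PGL}_N$ on a smooth $S$-scheme $U$ of finite type, with a quotient $\pi:U\to M$. For a geometric point $x\in U(k)$, write $G_x$ for its stabilizer scheme and put
$$H_x=(G_x)^0_{\rm red},\qquad N_x=\operatorname{coker}(\mathfrak g\to T_xU_k).$$

**Definition 2.2.** The action is *of quiver type and width at most $n$* if the following hold whenever the orbit of $x$ is closed in $U_k$.

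* **(Q1)** $H_x=B_x^\times$ for a semisimple unital subalgebra $B_x=\prod\operatorname{End}(V_i)$ of $\mathrm{Mat}_N(k)$, with $\sum\dim V_i\le n$.
* **(Q2)** $H_x$ acts trivially on $\operatorname{Lie}G_x/\operatorname{Lie}H_x$.
* **(Q3)** $N_x$ is an admissible $H_x$-module.

The action is *strict* if moreover $G_x=H_x$ for all such $x$.

**Lemma 2.3.** *Each of the spaces (i)–(iii) is the quotient of a strict action of quiver type and width at most $n$.*

*Proof.* In case (i), take the usual smooth open subscheme $U$ of a Quot scheme [Lan]. It parametrizes semistable bundles $E$ together with a basis of sections of a large fixed twist. Closed orbits correspond to polystable bundles $E=\bigoplus V_i\otimes E_i$, with the $E_i$ stable and distinct. At such a point, $G_x=\operatorname{End}(E)^\times$, and
$$N_x=\operatorname{Ext}^1(E,E)=\bigoplus_{i,j}\operatorname{Hom}(V_i,V_j)\otimes\operatorname{Ext}^1(E_i,E_j)$$
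is a quiver module $Q$. Each $E_i$ has rank $n_ir/n$ for a positive integer $n_i$, and $\sum n_i\dim V_i=n$. This bounds the width.

In case (ii), the determinant map is smooth, because its differential $\operatorname{tr}:\operatorname{Ext}^1(E,E)\to H^1(\mathcal O)$ is surjective for every bundle $E$. At a polystable point of its fibre, $N_x=\ker(\operatorname{tr})\subset Q$. On $Q^H=\bigoplus\operatorname{Ext}^1(E_i,E_i)$, the trace is $\sum(\dim V_i)\operatorname{tr}_{E_i}$. Since $n$ is invertible in $k$, so is some $\dim V_i$. Hence $N_x+Q^H=Q$, and $\overline{N_x}=\overline Q$.

Case (iii) is the same as case (i), with semisimple modules over the free algebra in place of polystable bundles. ∎

## 3. Desingularization

For a closed subscheme $Z\subset W$ with ideal $I$, write
$$D(Z,W)=\operatorname{Spec}_W\mathcal O_W[t,It^{-1}]$$
for the deformation to the normal cone. Write $\operatorname{Sub}_e(\mathrm{Mat}_N)$ for the closed subscheme of the Grassmannian that parametrizes unital subalgebras of rank $e$.

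Fix an action of quiver type and width at most $n$. Let $e$ be the largest dimension of a stabilizer, and suppose $e>1$.

### 3.1. The centre

Define
$$Z=\{(B,x)\in\operatorname{Sub}_e(\mathrm{Mat}_N)\times U:\ B^\times\text{ fixes }x\}.$$
This is a closed subscheme. Indeed, $B^\times$ is a fibrewise dense principal open subset of a vector bundle. Locally on the base, the closed condition $bx=x$ is therefore given by polynomials in $b$, and $Z$ is defined by their coefficients.

**Proposition 3.1.** *The scheme $Z$ is smooth over $S$. The projection $Z\to U$ is a closed immersion with image $\{x:\dim G_x=e\}$. Its normal space at $x$ is $\overline{N_x}$.*

*Proof.* If $\dim G_x=e$, then the orbit of $x$ is closed, since a boundary orbit would have a larger stabilizer. By (Q1), $(B_x,x)$ is then the unique geometric point of $Z$ above $x$. So $Z\to U$ is proper, is injective on geometric points, and has the stated image.

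Fix such a point, and write $B=B_x$, $H=H_x$, $T=T_xU_k$ and $\mathfrak m=\mathfrak g/\mathfrak h$. The module $\mathfrak m=\mathrm{Mat}_N/B$ is a quiver module. By (Q2) there is an exact sequence
$$0\to\mathfrak m/K\to T\to N_x\to0$$
with $K$ trivial. Lemma 2.1 gives $H^1(H,T)=0$ and an exact sequence
$$0\to\overline{\mathfrak m}\to\overline T\to\overline{N_x}\to0.\tag{1}$$

*Smoothness.* Let $A\to A_0$ be a small extension of Artin local rings over $S$, with kernel $J$ and residue field $k$. Let $(B_0,x_0)\in Z(A_0)$ reduce to $(B,x)$. By lifting matrix units, we see that $B_0$ is conjugate to a standard product of matrix algebras defined over $\mathbb Z$. So it lifts to a subalgebra $B_A$.

Choose any lift $x_A\in U(A)$ of $x_0$. For $h\in B_A^\times$, the difference $hx_A-x_A$ defines a 1-cocycle $H\to T\otimes J$. This cocycle is a coboundary, so $x_A$ can be corrected to a fixed point. Hence $Z$ is smooth.

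*Tangent spaces.* The tangent space of $\operatorname{Sub}_e(\mathrm{Mat}_N)$ at $B$ is $\operatorname{Der}(B,\mathrm{Mat}_N/B)$. All these derivations are inner, because $B$ is separable. So the action of $\mathfrak g$ identifies this tangent space with $\overline{\mathfrak m}$. It follows that every tangent vector of $Z_k$ has the form
$$(\zeta B,\ \zeta x+\tau),\qquad \zeta\in\mathfrak g,\quad \tau\in T^H.$$
If $\zeta x+\tau=0$, then $\zeta$ vanishes in $\overline{\mathfrak m}$ by (1), and so the tangent vector is zero.

Thus $Z\to U$ is unramified, and hence is a closed immersion. Its tangent space is $\mathfrak gx+T^H$, so (1) identifies the normal space. ∎

### 3.2. One step

Let $I$ be the ideal of $Z$, and put $D=D(Z,U)$. By Proposition 3.1, $D$ is smooth over $S'=\mathbb A^1_S$. Its fibre over $t=0$ is the normal bundle $\nu$ of $Z$, and its other fibres are copies of $U$. Put
$$\mathcal R=\bigoplus_{j\in\mathbb Z}\mathcal R_j,\qquad \mathcal R_j=(\pi_*I^j)^G\,t^{-j},$$
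where $I^j=\mathcal O_U$ for $j\le0$. Let
$$M'=\operatorname{Spec}_M\mathcal R\setminus V(\mathcal R_{>0}),$$
and let $U'\subset D$ be its preimage. Then $U'\to M'$ is a quotient. The grading gives an action of $\mathbb G_m$ that commutes with $G$.

The invariants in the ideal $(It^{-1})$ are generated by $\mathcal R_{>0}$. So $U'$ consists of the points whose orbit closure misses $V(It^{-1})=Z\times\mathbb A^1$.

**Proposition 3.2.** *The action of $G$ on $U'$ over $S'$ is of quiver type and width at most $n$. All its stabilizers have dimension less than $e$. If the original action is strict and $n!$ is invertible, then the new action is strict.*

*Proof.* An orbit that is closed in a geometric fibre of $U'$ is closed in the corresponding fibre of $D$. All the claims are therefore clear where $t\neq0$.

Consider a point $y=(x,v)$ with $x\in Z(k)$ and $0\ne v\in\nu_x$. Put $H=H_x$, and identify $\nu_x$ with $\overline Q$ for a quiver module $Q$. Since $\overline Q^H=0$, the group $H$ does not fix $v$. Hence $\dim G_y<e$.

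*The stabilizer.* Lift $v$ to a quiver representation $\tilde v\in Q$, and let $\operatorname{Stab}_H(v)$ be the stabilizer scheme of $v$. The map
$$c:\operatorname{Stab}_H(v)\to Q^H,\qquad h\mapsto h\tilde v-\tilde v,$$
is a homomorphism with kernel $\operatorname{End}(\tilde v)^\times$. It has finite image on $k$-points, because a matrix is conjugate to only finitely many of its scalar translates. Therefore
$$H_y=\operatorname{End}(\tilde v)^\times.$$
If $n!$ is invertible, taking the trace on each loop shows that $c=0$ as a morphism of schemes. If also $G_x=H$, then $G_y=H_y$. This proves the assertion about strictness.

*Condition (Q1).* Now assume that $Gy$ is closed. Then $Gy\cap\nu_x$ is a closed finite union of $H$-orbits of equal dimension, so $Hv$ is closed. The closure of $H\tilde v$ therefore lies in $H\tilde v+Q^H$. All orbits in this set have the same dimension, so $H\tilde v$ is closed.

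Every representation degenerates to its semisimplification. Hence $\tilde v=\bigoplus W_j\otimes\Sigma_j$ for distinct simple representations $\Sigma_j$. This gives (Q1), since $\sum\dim W_j\le\sum\dim V_i\le n$.

*Conditions (Q2) and (Q3).* There is a standard exact sequence of $H_y$-modules
$$0\to\operatorname{End}(\tilde v)\to\mathfrak h\xrightarrow{\ \zeta\mapsto\zeta\tilde v\ }Q\to\operatorname{Ext}^1(\tilde v,\tilde v)\to0.$$
Its last term is a quiver module for $H_y$. Let $\mathfrak a$ and $P$ be the kernel and cokernel of the induced map $\mathfrak h\to\overline Q$. Then $\mathfrak a/\operatorname{Lie}H_y$ embeds in $Q^H$, so it is trivial. Also, $P$ is the quotient of $\operatorname{Ext}^1(\tilde v,\tilde v)$ by a trivial submodule, so it is admissible.

The infinitesimal action maps the sequence $0\to\mathfrak h\to\mathfrak g\to\mathfrak m\to0$ to the sequence
$$0\to\nu_x\to T_y\nu_k\to T_xZ_k\to0.$$
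By the proof of Proposition 3.1, the kernel $K_1$ and cokernel $K_2$ of $\mathfrak m\to T_xZ_k$ are trivial modules. The snake lemma gives
$$0\to\mathfrak a\to\operatorname{Lie}G_y\to K_1\to P\to N_y\to K_2\to0.$$
Thus $\operatorname{Lie}G_y/\operatorname{Lie}H_y$ is an extension of trivial modules. It is trivial because $H^1(H_y,k)=0$. Finally, $N_y$ is admissible by Lemma 2.1(2). ∎

### 3.3. Proof of Theorem A(1)

Start with the action of Lemma 2.3 and iterate Proposition 3.2. After $i$ steps we have a quotient $U_i\to M_i$, a smooth map
$$(t_1,\dots,t_i):U_i\to\mathbb A^i_S,$$
and an action of $\mathbb T_i=\mathbb G_m^i$ commuting with $G$. By its definition, the next centre is $\mathbb T_i$-stable. After finitely many steps, say $\ell$, every stabilizer in $G$ has dimension 1. Put
$$\Gamma=\mathrm{PGL}_N\times\mathbb T_\ell,\qquad\mathcal N=[U_\ell/\Gamma].$$
This stack is smooth over $S$, and the divisors $t_i=0$ have relative simple normal crossings. The morphism $\mathcal N\to[U/\mathrm{PGL}_N]$ supplies the Azumaya algebra.

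The schemes $Z$, $D$ and $U'$ commute with base change. A step whose centre becomes empty only multiplies $U$ by $\mathbb G_m$, and does not change the stack. So $\mathcal N$ commutes with base change.

*The open part.* Over $M\setminus\pi(Z)$, a step just multiplies $U$ by $\mathbb G_m$. Moreover,
$$U'|_{t\ne0}=\pi^{-1}(M\setminus\pi(Z))\times\mathbb G_m.$$
So nothing is modified over $M^s$. The locus $t_1\cdots t_\ell\ne0$ is $U^\circ\times\mathbb T_\ell$, where $U^\circ$ is the preimage of an open subset of $M$ containing $M^s$. All stabilizers on $U^\circ$ have dimension 1, which forces $U^\circ=\pi^{-1}(M^s)$. Hence this locus in $\mathcal N$ is exactly $M^s$.

*The quotient by the torus.* We claim that there is a $\mathbb T_i$-quotient $q_i:M_i\to\overline M_i$ with two properties:

* $\overline M_i$ is projective over $M$;
* locally on $\overline M_i$, the weights of the invertible eigenfunctions on $M_i$ have finite index in the character lattice.

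This is clear for $i=0$. Given $q_i$, put
$$\overline M_{i+1}=\operatorname{Proj}_{\overline M_i}(q_{i*}\mathcal R_{\ge0})^{\mathbb T_i}.$$
Work over a small affine open subset of $\overline M_i$. Then $M_{i+1}$ is covered by the affine sets $\{f\ne0\}$, where $f\in\mathcal R_j$ is a $\mathbb T_i$-eigenfunction and $j>0$. After replacing $f$ by a power times a unit, we may take it to be $\mathbb T_i$-invariant. The quotient of $\{f\neq0\}$ is then the chart $D_+(f)$, and $f$ is the required new invertible eigenfunction. This proves the claim.

Consequently, $U_\ell\to\overline M_\ell$ is a quotient for $\Gamma$, and $\Gamma$ acts with finite stabilizers.

*Properness.* The map $\mathcal N\to\overline M_\ell$ is of finite type and universally closed. For separatedness we use Mumford's argument. Work over an affine open subset of $\overline M_\ell$. Let $\mathcal O$ be a discrete valuation ring with uniformizer $\varpi$ and fraction field $F$. Suppose that $x$ and $gx$ lie in $U_\ell(\mathcal O)$, with $g\in\Gamma(F)$. We must show that $g\in\Gamma(\mathcal O)$.

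By the Cartan decomposition, we may assume that $g=\lambda(\varpi)$ for a cocharacter $\lambda$. Every function of negative $\lambda$-weight then vanishes at the reduction $\bar x$. So $\lim_{s\to0}\lambda(s)\bar x$ exists, and it is fixed by $\lambda$. Since stabilizers are finite, $\lambda$ is trivial.

Thus $\mathcal N\to\overline M_\ell$ is proper, and $\mathcal N$ has finite inertia. Its coarse space is finite over $\overline M_\ell$ and has the same structure sheaf, so it equals $\overline M_\ell$. ∎

### 3.4. Proof of Theorem A(2)

If $n!$ is invertible, all the actions above are strict. So $\mathrm{PGL}_N$ has trivial stabilizers on $U_\ell$. Every stabilizer of $\mathcal N$ is therefore a finite subgroup scheme of $\mathbb T_\ell$, and is diagonalizable.

We use the following theorem of Bergh [Ber, Theorem 1.2].

> Let $\mathcal X$ be a smooth, finitely presented tame stack with diagonalizable stabilizers over a quasi-compact scheme $S$, equipped with an ordered relative simple normal crossings divisor. There is a sequence of blow-ups in smooth centres and root constructions after which the coarse space is smooth over $S$. The transformed divisor induces a relative simple normal crossings divisor on it. The sequence is functorial for smooth stabilizer-preserving morphisms.

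Apply this to $\mathcal N$, and let $\widetilde M$ be the resulting coarse space. Functoriality for $M^s\to\mathcal N$ and for $M^s\to S$ shows that $M^s$ is not modified. Blow-ups induce projective morphisms on coarse spaces, and root constructions leave coarse spaces unchanged. So $\widetilde M$ is projective over $\overline M_\ell$, and hence over $M$. ∎

### 3.5. Proof of Proposition B

Let $\mathcal O=k(a,b)[[t]]$, with fraction field $F$, and put
$$\Lambda=\mathcal O\langle x,y\rangle/(xy-yx-t,\ x^p-a,\ y^p-b).$$
This algebra is free of rank $p^2$. Its generic fibre is central simple, being a fibre of the Weyl algebra over its centre. The generators $(x,y,0,\dots,0)$ define an $F$-point of $M^s$. This point extends to $M(\mathcal O)$, because $\Lambda$ preserves a lattice over a splitting field.

Suppose that a tame stack as in the statement exists. By the valuative criterion for proper tame morphisms [BV], the $F$-point extends over a root stack of $\operatorname{Spec}\mathcal O$. It therefore extends over $\mathcal O'=k(a,b)[[t^{1/j}]]$ for some $j$. So the generic fibre of $\Lambda'=\Lambda\otimes\mathcal O'$ contains an Azumaya order.

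However, the reduction of $\Lambda'$ is the field $k(a^{1/p},b^{1/p})$. Every nonzero element of the generic fibre is thus a unit of $\Lambda'$ times a power of $t^{1/j}$. Hence $\Lambda'$ is the unique maximal order, and it is not Azumaya. Since Azumaya orders are maximal, this is a contradiction. ∎

## 4. The singularities of the scheme of limits

All schemes in this section are over $R$, and we write $\mathsf S_n=\mathsf S_{n,R}$.

### 4.1. Deformations to the normal cone occur in $\mathsf S_n$

Fix $q\geq1$ and $1\le b\le q^2$, and put $n=q+2$. Let $\mathcal G$ be the scheme of bases $(w_1,\dots,w_{q^2})$ of $\mathrm{Mat}_q$. Let $Z_b\subset\mathcal G$ be the locus where $w_1,\dots,w_b$ span a unital subalgebra. Its ideal $I_b$ is generated by the coefficients of $w_h$, for $h>b$, in $1$ and in the products $w_iw_j$ with $i,j\le b$. The map $Z_b\to\operatorname{Sub}_b(\mathrm{Mat}_q)$ is smooth and surjective.

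**Proposition 4.1.** *There is a smooth morphism $\mathrm{GL}_{n^2}\times D(Z_b,\mathcal G)\to\mathsf S_n$.*

*Proof.* Write $D=D(Z_b,\mathcal G)$. Index rows and columns by $0,1,\dots,q,\infty$, and regard $\mathrm{Mat}_q$ as the middle block of $\mathrm{Mat}_n$. Let $\Lambda\subset\mathrm{Mat}_n(\mathcal O_D)$ be the free submodule with basis
$$\begin{gathered}
E_{00},\ E_{\infty\infty},\ E_{0\infty},\ E_{0i},\ E_{i\infty},\ tE_{\infty0},\ tE_{i0},\ tE_{\infty i}\qquad(1\le i\le q),\\
w_1,\dots,w_b,\ tw_{b+1},\dots,tw_{q^2}.
\end{gathered}\tag{2}$$
Since $I_b\mathcal O_D\subset(t)$, the module $\Lambda$ is the preimage of a block upper triangular subalgebra of $\mathrm{Mat}_n(\mathcal O_D/t)$. So it is a unital algebra. It equals $\mathrm{Mat}_n$ on the schematically dense open set $t\ne0$. Allowing a change of basis gives a morphism $\mathrm{GL}_{n^2}\times D\to\mathsf S_n$.

We identify the source with a smooth $\mathsf S_n$-scheme $Y$. Let $\mathcal A$ be the universal algebra on $\mathsf S_n$. The scheme $Y$ parametrizes the following three sets of data.

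**(a)** Orthogonal idempotents with $e_0+e_1+e_\infty=1$, such that $\mathcal A_{ij}=e_i\mathcal Ae_j$ has rank $n_in_j$. Here $(n_0,n_1,n_\infty)=(1,q,1)$.

**(b)** Generators $\alpha$ of $\mathcal A_{0\infty}$ and $\beta$ of $\mathcal A_{\infty0}$, and a basis $(v_i)$ of $\mathcal A_{1\infty}$, subject to two open conditions.

* The pairing $\mathcal A_{01}\times\mathcal A_{1\infty}\to\mathcal A_{0\infty}$ is perfect. Let $(u_i)$ be the dual basis, so that $u_iv_j=\delta_{ij}\alpha$.
* The families $(v_i\beta)$ and $(\beta u_i)$ are bases of $\mathcal A_{10}$ and $\mathcal A_{\infty1}$ respectively.

Given (a) and (b), define a function $t$ by $\beta\alpha=te_\infty$. The left module $\mathcal Ae_\infty$ has basis $(\alpha,v_1,\dots,v_q,e_\infty)$. This gives a homomorphism $\rho:\mathcal A\to\mathrm{Mat}_n$ with
$$\rho(\alpha)=E_{0\infty},\quad\rho(u_i)=E_{0i},\quad\rho(v_i)=E_{i\infty},\quad\rho(\beta)=tE_{\infty0}.$$
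Define a linear map $\mu:\mathrm{Mat}_q\to\mathcal A_{11}$ by $\mu(E_{ij})=v_i\beta u_j$. Then $\rho\mu$ is multiplication by $t$.

**(c)** Elements $y_1,\dots,y_b\in\mathcal A_{11}$ and $w_{b+1},\dots,w_{q^2}\in\mathrm{Mat}_q$, such that $(\rho(y_i),w_h)$ is a basis of $\mathrm{Mat}_q$ and $(y_i,\mu(w_h))$ is a basis of $\mathcal A_{11}$.

The choice (a) is smooth because idempotents lift through nilpotent ideals. The choices (b) and (c) are open subsets of vector bundles. Thus $Y\to\mathsf S_n$ is smooth, and so the Azumaya locus is schematically dense in $Y$.

On that locus, $\rho$ is a homomorphism of Azumaya algebras of equal rank, and hence an isomorphism. As $\beta$ is nowhere zero, $t$ is a unit there. Therefore $t$ is a nonzerodivisor on $Y$.

Put $w_i=\rho(y_i)$ for $i\le b$. The data provide the basis
$$e_0,\ e_\infty,\ \alpha,\ u_i,\ v_i,\ \beta,\ v_i\beta,\ \beta u_i,\ y_1,\dots,y_b,\ \mu(w_{b+1}),\dots,\mu(w_{q^2})$$
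of $\mathcal A$, and $\rho$ carries it to the list (2). So $\rho$ is injective, and the span of (2) is a unital algebra. This says that $I_b\mathcal O_Y\subset(t)$. Since $t$ is a nonzerodivisor, the map $(w,t):Y\to\mathcal G\times\mathbb A^1$ lifts uniquely to $D$.

Comparing this basis of $\mathcal A$ with the standard one gives a morphism $Y\to\mathrm{GL}_{n^2}\times D$ over $\mathsf S_n$. Conversely, the list (2) provides the data (a)–(c) on $\Lambda$. These two constructions are inverse to each other. ∎

### 4.2. Schemes of subalgebras are universal

**Lemma 4.2.** *Let $(Z,z)$ be a pointed scheme of finite type. For every sufficiently large $q$, there are an integer $b$ and smooth morphisms $Z\leftarrow Z'\to Z_b$, the first of which has $z$ in its image.*

*Proof.* We use Mnëv–Sturmfels universality in the form proved by Lee and Vakil [LV, Theorem 1.3 and §2.1], after base change from $\mathbb Z$. It gives a smooth morphism to $Z$, with $z$ in its image, from an *incidence scheme* $X_0$. This scheme parametrizes distinct labelled points $P_i$ and lines $L_j$ in $\mathbb P^2$. The incidences and non-incidences are prescribed, and four of the points are fixed as the standard frame.

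Let $\mathcal I$ be the set of prescribed incidences. Let $X_1$ be the closed subscheme of the product of planes and dual planes defined by these incidences alone. It contains $\mathrm{PGL}_3\times X_0$ as an open subscheme.

Write
$$R^q=\bigoplus_iRp_i\ \oplus\ V\ \oplus\ \bigoplus_jRl_j,\qquad V=R^3.$$
Let $E\subset\mathrm{Mat}_q$ be spanned by the projectors $\varepsilon_a$ onto these summands. Regard $P_i$ as a line in $\operatorname{Hom}(Rp_i,V)$, and $L_j$ as a line in $\operatorname{Hom}(V,Rl_j)$. The subbundle
$$E\ \oplus\ \bigoplus_iP_i\ \oplus\ \bigoplus_jL_j\ \oplus\bigoplus_{(i,j)\notin\mathcal I}\operatorname{Hom}(Rp_i,Rl_j)$$
is a subalgebra exactly when $L_jP_i=0$ for all $(i,j)\in\mathcal I$. Let $b$ be its rank.

Any subalgebra $B$ containing $E$ is the direct sum of its blocks $\varepsilon_aB\varepsilon_{a'}$. Fixing the ranks of these blocks identifies $X_1$ with an open and closed subscheme of the scheme $\operatorname{Sub}_b^E$ of subalgebras containing $E$.

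The conjugation map $\mathrm{GL}_q\times\operatorname{Sub}_b^E\to\operatorname{Sub}_b(\mathrm{Mat}_q)$ is smooth. To check the lifting criterion, suppose that $B$ contains $E$ modulo a nilpotent ideal. Lift the $\varepsilon_a$ to orthogonal idempotents $\tilde\varepsilon_a\in B$ with sum 1. Then $u=\sum\tilde\varepsilon_a\varepsilon_a$ is congruent to 1, and $u^{-1}Bu$ contains $E$.

We may therefore take
$$Z'=(\mathrm{GL}_q\times\mathrm{PGL}_3\times X_0)\times_{\operatorname{Sub}_b(\mathrm{Mat}_q)}Z_b.$$
Adding an unconstrained point multiplies $X_1$ by $\mathbb P^2$ and increases $q$ by one. So every larger $q$ works as well. ∎

**Lemma 4.3.** *Let $Z\subset W$ and $Z'\subset W'$ be closed subschemes of smooth schemes, with $W$ open in $\mathbb A^N$. Let $h:(Z',z')\to(Z,z)$ be smooth. Then the singularity types of $D(Z,W)$ above $(z,t=0)$ are exactly those of $D(Z',W')$ above $(z',t=0)$.*

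*Proof.* Note first that
$$D(Z\times0,W\times\mathbb A^c)=D(Z,W)\times\mathbb A^c.\tag{3}$$
Extend $h$ locally to $\tilde h:W'\to\mathbb A^N$. Using (3), replace $W'$ by $W'\times\mathbb A^N$, and $\tilde h$ by $(w,a)\mapsto\tilde h(w)+a$. After shrinking, we may then assume that $\tilde h:W'\to W$ is smooth.

Both $Z'$ and $\tilde h^{-1}(Z)$ are smooth over $Z$. So near $z'$, the first is cut out in the second by functions $y_1,\dots,y_c$ with independent relative differentials. Lift these functions to $W'$. Then $(\tilde h,y):W'\to W\times\mathbb A^c$ is smooth near $z'$, and $Z'$ is the preimage of $Z\times0$. The formation of $D$ commutes with flat base change, so the lemma follows from (3). ∎

### 4.3. Every reduced singularity lies on a deformation to the normal cone

**Lemma 4.4.** *Let $X$ be reduced, equidimensional, flat and of finite type over $R$, and let $\xi\in X$. Then the singularity type of $(X,\xi)$ occurs on some $D(Z,\mathbb A^N)$, at a point where $t=0$.*

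*Proof.* Replace $(X,\xi)$ by $(X\times\mathbb A^1,(\xi,0))$. We may assume that $X=\operatorname{Spec}R[x]/I$, of codimension $c$ in $\mathbb A^N$.

The scheme $X$ is smooth over $R$ at its generic points. Choose $f=(f_1,\dots,f_c)$ in $I$ that generate $I$ at all these points. The Jacobian matrix $Jf$ has rank $c$ there. By prime avoidance, there is $g\in R[x]$ such that:

* $g$ is a nonzerodivisor on $X$ and vanishes at $\xi$;
* $gI\subset(f_1,\dots,f_c)$;
* $g$ lies in the ideal of maximal minors of $Jf$.

The vanishing at $\xi$ is arranged by multiplying by the added coordinate. The last condition gives a polynomial $N\times c$ matrix $\Phi$ with $Jf\cdot\Phi=g\cdot\mathrm{Id}_c$.

Put
$$A=R[x][w_1,\dots,w_c]\subset R[x][g^{-1}],\qquad w_j=f_j/g^3.$$
We show that $\operatorname{Spec}A$ has the singularity of $X$.

Let $y$ denote the coordinates $x$ restricted to $X$, and put $\gamma=g(y)$. Define
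$$\phi:R[x]\to\mathcal O(X)[v_1,\dots,v_c],\qquad x\mapsto y+\gamma^2\Phi(y)v.$$
Taylor expansion gives
$$\phi(f_j)=\gamma^3v_j+\gamma^4Q_j,\qquad\phi(g)=\gamma\epsilon,\qquad\epsilon\equiv1\pmod\gamma,$$
for suitable polynomials $Q_j$ and $\epsilon$. So $\phi$ extends to a homomorphism
$$A\to A'=\mathcal O(X)[v][\epsilon^{-1}],\qquad w_j\mapsto\epsilon^{-3}(v_j+\gamma Q_j).$$

Since $gI\subset(f)$, we have $IA\subset g^2A$. Hence there are maps
$$\bigl(R[x]/(I,g)\bigr)[w]\twoheadrightarrow A/gA\to A'/gA'=\bigl(R[x]/(I,g)\bigr)[v],$$
where the outer terms are polynomial rings. The composite fixes the coefficients and sends $w_j$ to $v_j$, so it is an isomorphism. Thus $A/gA\cong A'/gA'$.

As $g$ is a nonzerodivisor in both rings, $A/g^iA\cong A'/g^iA'$ for all $i$. So $A\to A'$ is étale along $g=0$, and in particular at $(\xi,v=0)$. Since $\operatorname{Spec}A'$ is smooth over $X$, the type of $(X,\xi)$ occurs on $\operatorname{Spec}A$ at a point where $g=0$.

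Finally, take $Z=V(f_1,\dots,f_c,g^3)\subset\mathbb A^N$. The open subset of $D(Z,\mathbb A^N)$ where $s=g^3/t$ is invertible is $\operatorname{Spec}A[s^{\pm1}]$. On it, $t=g^3/s$ vanishes wherever $g$ does. ∎

### 4.4. Proof of Theorem C

The scheme $\mathsf S_n$ is integral and flat over $R$. Being reduced, equidimensional and flat near a point depends only on the singularity type. This proves necessity.

Conversely, suppose that $(X,\xi)$ has these properties. By Lemma 4.4, its type occurs on some $D(Z,\mathbb A^N)$ above a point $(z,0)$. Choose $Z\leftarrow Z'\to Z_b$ as in Lemma 4.2, and embed $Z'$ locally in an affine space. Two applications of Lemma 4.3 show that the type occurs on $D(Z_b,\mathcal G)$. By Proposition 4.1, it occurs on $\mathsf S_{q+2}$ for every sufficiently large $q$. ∎

### 4.5. Proof of Corollary D

Part 1 is immediate from Theorem C.

For part 2, apply Theorem C to $\operatorname{Spec}\mathbb Z[x]/(x^2-p)$ at the point $x=0$. It gives a nonempty open subset of $\mathsf S_{n,\mathbb Z}\otimes\mathbb F_p$ that is nowhere reduced. This open set misses the Azumaya locus, which is smooth and irreducible. It therefore misses the closure of that locus.

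For part 3, Nori's model is the closure of the Azumaya locus in the scheme of rank $n^2$ quotient algebras of $R\langle x_1,\dots,x_m\rangle$. Its frame bundle is the open subscheme of $\mathsf S_n\times(\mathbb A^{n^2})^m$ where the $m$ vectors generate the algebra. For $m\ge n^2$, this is smooth and surjective over $\mathsf S_n$.

Now let $O$ be the orbit closure of matrix multiplication among bilinear maps $\theta:W\times W\to W$, where $\dim W=n^2$. Let $\widetilde O\subset O\times W^2$ be the open set of triples $(\theta,a,b)$ for which $P=\theta(-,b)$ and $L=\theta(a,-)$ are invertible. The product
$$x*y=\theta(P^{-1}x,L^{-1}y)$$
has unit $\theta(a,b)$. It is a matrix algebra whenever $\theta$ lies in the dense orbit. So we obtain a morphism
$$\widetilde O\to\mathsf S_n\times\mathrm{GL}(W)^2,\qquad(\theta,a,b)\mapsto(*,P,L).$$
Its inverse is given by $\theta(x,y)=Px*Ly$, $a=P^{-1}1$ and $b=L^{-1}1$. Hence every singularity type of $\mathsf S_n$ occurs on $O$. ∎
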